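# Almost no numerical semigroup is a Weierstrass semigroup

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hurwitz asked which numerical semigroups occur as Weierstrass semigroups. We prove that almost none do. The number of numerical semigroups of genus $g$ grows like $(1.6180\ldots)^g$. We show that only $O(1.6016^g)$ of them occur at a rational place of a function field, even if all constant fields are allowed. The same bound holds for the number of semigroups whose monomial curve is smoothable. The proof combines a new obstruction, which extends Buchweitz's quadratic inequality, with a sharp threshold theorem and an entropy argument.

## 1. Introduction

A *numerical semigroup* is an additive submonoid $S\subseteq\mathbb N=\{0,1,\dots\}$ whose set of gaps $G=\mathbb N\setminus S$ is finite. Its *genus* is $g=|G|$ and its *Frobenius number* is $F=\max G$. We assume $g\ge1$, so that $g\le F\le 2g-1$.

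Let $P$ be a place of degree one of a function field of genus $g$. The pole orders at $P$ of the functions regular outside $P$ form a numerical semigroup of genus $g$, the *Weierstrass semigroup* of $P$. These semigroups control the parameters of algebraic geometry codes, and they have been computed for many families of curves. For example, Castellanos, Mendoza and Quoos [CMQ] determine them at the totally ramified places of a large class of Kummer extensions. Behind such computations lies the question of Hurwitz [Hu]: which numerical semigroups occur at all?

### Previous results

Semigroups of small weight occur, by work of Eisenbud–Harris [EH] and Pflueger [Pf]. So do all semigroups of genus less than 13, by Eisenbud–Schreyer [ES].

Buchweitz [Bu] found the first semigroup that does not occur. He used the necessary condition $|G+G|\le 3g-3$ for $g\geq 2$, which has analogues for longer sums. Further examples come from coverings of curves [To], and from the syzygy obstruction introduced in 2026 in [ES].

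Let $n_g$ be the number of numerical semigroups of genus $g$. Zhai [Zh] proved that $n_g/\varphi^g$ tends to a positive constant, where $\varphi=(1+\sqrt5)/2$. Answering a question of Komeda [Ko], Kaplan and Ye [KY] showed that Buchweitz's conditions exclude only $o(n_g)$ semigroups. They also showed that the Eisenbud–Harris theorem realizes only $o(n_g)$. They wrote that "the overall proportion of Weierstrass semigroups remains completely unknown"; see also [Ka, §5.5]. To my knowledge, it was not even known that a positive proportion of semigroups fail to occur.

### New results

Call $S$ *realizable over a field $k$* if at least one of the following holds.

**(a)** $S$ is the Weierstrass semigroup of a place of degree one of a function field over $k$.

**(b)** The ring $k[[S]]=k[[t^s:s\in S]]$ deforms to Gorenstein singularities. This means that there are a complete discrete valuation ring $O$, with uniformizer $\pi$ and residue field $k$, and a complete Noetherian local flat $O$-algebra $R$, such that $R/\pi R\cong k[[S]]$ over $k$ and $R[1/\pi]$ is Gorenstein.

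Condition (b) holds whenever the monomial curve of $S$ is smoothable. For the relation between smoothability and (a), see [Pi] and [St].

Let $c=1.6015\ldots$ be the positive solution of
$$\log c=\frac1c-\frac{1-\log 2}{2}.\tag{1}$$
All logarithms are natural.

**Theorem 1.** *Let $w_g$ be the number of numerical semigroups of genus $g$ that are realizable over at least one field. Then*
$$\limsup_{g\to\infty}w_g^{1/g}\le c,\qquad\text{and hence}\qquad \frac{w_g}{n_g}=O(0.99^g).$$
*In particular, Weierstrass semigroups have density zero, and almost every monomial curve of genus $g$ is not smoothable.*

The second estimate follows from the first and Zhai's theorem, because $c<1.6016<0.99\,\varphi$.

To state the obstruction, put
$$K=\{x\in\mathbb Z: F-x\notin S\},\qquad d=2g-1-F.$$
This is the standard canonical ideal of $S$. The definition gives
$$S\subseteq K\subseteq\mathbb N,\qquad K+S\subseteq K,\qquad |K\setminus S|=d,\qquad |\mathbb N\setminus K|=g-d,$$
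and $K$ contains every integer greater than $F$.

For $1\le p\le n$, let $\partial$ be the matrix of
$$(e_1+\dots+e_n)\wedge-\ :\ \textstyle\bigwedge^{p-1}k^n\longrightarrow\bigwedge^pk^n$$
in the standard bases. Its columns are indexed by the $(p-1)$-subsets $I$ of $\{1,\dots,n\}$, and its rows by the $p$-subsets $J$. Given $a_1,\dots,a_n\in K$, write $a(I)=\sum_{i\in I}a_i$. For $s\in\mathbb Z$, let $\partial_s$ be the submatrix formed by

- the columns $I$ with $s+a(I)\in K$, and
- the rows $J$ with $s+a(J)\notin K$.

**Theorem 2.** *If $S$ is realizable over $k$, then for all $1\le p\le n$ and all $a_1,\dots,a_n\in K$, not necessarily distinct,*
$$\sum_{s\in\mathbb Z}\operatorname{rank}_k\partial_s\ \le\ \binom{n-1}{p-1}\,d.\tag{2}$$

If $p=n$ and the $a_i$ list $K\cap[0,F]$, then (2) says $|(K+K)\setminus K|\le d$. For $g\ge2$ this gives
$$g-2d\le|\mathbb N\setminus(K+K)|\le 2F-1-|G+G|,$$
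and so recovers Buchweitz's inequality $|G+G|\le3g-3$. We will use $n$ large and $p/n$ roughly between $1/2$ and $2/3$.

### The idea

This informal outline is not used in the proofs.

Let $m$ be the least positive element of a typical semigroup. Then $F\approx2m$, and the gaps in $(m,2m)$ resemble a random set of density $\sigma=\varphi^{-2}\approx0.38$ (see [KY], [BKS]). Hence $d\approx2\sigma m$, and $K\cap[0,m]$ resembles a random set of density $\sigma$.

Choose small $a_i$ with distinct subset sums, and take $p\approx(1-\sigma)n$. For about $m$ values of $s$, the matrix $\partial_s$ is a random submatrix of $\partial$ with about $\binom{n-1}{p-1}$ rows and about as many columns. We show that such a submatrix has nearly full rank. Then (2) forces $m\lesssim d$, that is, $\sigma\ge1/2$, which is false. Buchweitz's inequality forces only $\sigma\ge1/3$.

### Sources of the methods

The matrix behind (2) is a Koszul flattening, a tool of Landsberg and Ottaviani [LO] for bounding the border rank of tensors. Lemma 3 is an instance of the known fact that such bounds hold for all finite algebras [Ga]. Section 3 adapts the proof by Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [KK+] that Reed–Muller codes achieve capacity on erasure channels. Section 4 is a variant of the pinning lemma of Montanari [Mo] and Raghavendra–Tan [RT].

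## 2. Proof of Theorem 2

**Lemma 3.** *Let $A$ be a commutative algebra of dimension $d$ over a field $k$, and let $y=(y_1,\dots,y_n)\in A^n$. The map $y\wedge-:\bigwedge_A^{p-1}A^n\to\bigwedge_A^pA^n$ has rank at most $\binom{n-1}{p-1}d$ over $k$.*

*Proof.* Extend scalars to $k(z)$ and replace $y_1$ by the unit $y_1+z$. This cannot lower the rank, since the original matrix is the specialization at $z=0$. So we may assume that $y_1$ is a unit.

Then $y,e_2,\dots,e_n$ is a basis of $A^n$. The image of the map is therefore free over $A$, with basis the elements $y\wedge e_I$ for $I\subseteq\{2,\dots,n\}$ and $|I|=p-1$. ∎

### Case (a)

Let $P$ be the place. Write $\mathcal L(\cdot)$ for Riemann–Roch spaces and $\ell(\cdot)$ for their dimensions. If $W$ is a canonical divisor and $x\in\mathbb Z$, Riemann–Roch gives
$$\ell(W-(x-1)P)-\ell(W-xP)=\begin{cases}1&x\notin S,\\0&x\in S.\end{cases}$$
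Taking $x=F$, we find an effective divisor $D\sim W-(F-1)P$ whose support does not contain $P$. It has degree $d$.

Put $L_j=\bigcup_{x}\mathcal L(jD+xP)$ for $j=1,2$. By the displayed formula, the set of values $-v_P(f)$ for nonzero $f\in L_1$ is exactly $K$. Let $1/t$ be a local parameter at $P$. For each $x\in K$ choose $f_x\in L_1$ with expansion
$$f_x=t^x+\text{lower powers of }t.$$
Define
$$\Phi:\ \textstyle\bigwedge^{p-1}k^n\otimes L_1\to\bigwedge^pk^n\otimes(L_2/L_1),\qquad e_I\otimes f\mapsto\sum_i(e_i\wedge e_I)\otimes f_{a_i}f.$$

*Upper bound for the rank.* Let $\mathcal O$ be the ring of functions regular on the support of $D$. Choose $\zeta\in\mathcal O$ whose order at each place of this support equals the coefficient of that place in $D$. Then $A=\mathcal O/\zeta\mathcal O$ has dimension $d$.

Multiplication by $\zeta$ gives a map $L_1\to A$, and multiplication by $\zeta^2$ gives an injection $L_2/L_1\to A$. These maps intertwine $\Phi$ with $y\wedge-$, where $y_i=\zeta f_{a_i}$. By Lemma 3, $\operatorname{rank}\Phi\le\binom{n-1}{p-1}d$.

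*Lower bound for the rank.* Let $V_s$ be a complement to $\ker\partial_s$ in the domain of $\partial_s$. Lift $v=\sum v_Ie_I\in V_s$ to $\tilde v=\sum v_I\,e_I\otimes f_{s+a(I)}$. We claim that the linear map $(v_s)_s\mapsto\Phi(\sum_s\tilde v_s)$ is injective on $\bigoplus_s V_s$.

Take a nonzero element, and let $s$ be the largest index with $v_s\ne0$. Since $\partial_sv_s\neq0$, there is a $J$ with $s+a(J)\notin K$ and $(\partial v_s)_J\ne0$. The $e_J$-component of the image is represented by a function with expansion
$$(\partial v_s)_J\,t^{s+a(J)}+\text{lower powers of }t.$$
This function is not in $L_1$, which proves the claim. Hence $\operatorname{rank}\Phi\ge\sum_s\operatorname{rank}\partial_s$, and (2) follows.

### Case (b)

We use standard properties of canonical modules [BH, §3.3]. We also use that the canonical module of $k[[S]]$ is $k[[K]]$, the module of power series supported on $K$ [Jä].

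The element $\pi$ is a nonzerodivisor of $R$, and $R/\pi R$ is a one-dimensional domain. So $R$ is a two-dimensional Cohen–Macaulay domain. Put $\mathfrak p=\pi R$. Then $R_{\mathfrak p}$ is a discrete valuation ring with residue field $k((t))$.

The canonical module $\omega$ of $R$ is torsion-free, and $\omega/\pi\omega\cong k[[K]]$. By Nakayama's lemma, a lift of $1\in k[[K]]$ generates $\omega_{\mathfrak p}$. Dividing by this lift, we may assume
$$R\subseteq\omega\subseteq R_{\mathfrak p}.$$
The reduction $R_{\mathfrak p}\to k((t))$ then maps $\omega$ onto $k[[K]]$ with kernel $\pi\omega$. It maps $R$ onto $k[[S]]$ with kernel $\pi R$.

It follows that $\omega/R$ and $\omega^2/\omega$ have no $\pi$-torsion. They are finitely generated $R$-modules that vanish at $\mathfrak p$, so their reductions modulo $\pi$ are finite-dimensional over $k$. They are $\pi$-adically separated and $O$ is complete, so they are free $O$-modules of finite rank. The rank of $\omega/R$ is $|K\setminus S|=d$.

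Choose $y_i\in\omega$ lifting $t^{a_i}$, and define
$$\Phi:\ \textstyle\bigwedge^{p-1}O^n\otimes_O(\omega/R)\to\bigwedge^pO^n\otimes_O(\omega^2/\omega),\qquad e_I\otimes f\mapsto\sum_i(e_i\wedge e_I)\otimes y_if.$$

The ring $R'=R[1/\pi]$ is a one-dimensional Gorenstein domain. So $\omega'=\omega[1/\pi]$ is an invertible fractional ideal containing $R'$, and $A=R'/(\omega')^{-1}$ is Artinian. The $A$-module $\omega'/R'=\omega'\otimes_{R'} A$ is invertible, hence free of rank one, and $\omega'^2/\omega'$ is its tensor square. Thus $A$ has dimension $d$ over the field $O[1/\pi]$, and $\Phi[1/\pi]$ is a map of the form in Lemma 3. Therefore $\Phi$, and also $\Phi\bmod\pi$, has rank at most $\binom{n-1}{p-1}d$.

Compose $\Phi\bmod\pi$ with the map induced by $\omega^2/\omega\to k((t))/k[[K]]$. The result is
$$e_I\otimes t^x\mapsto\sum_i(e_i\wedge e_I)\otimes t^{x+a_i}\pmod{k[[K]]}\qquad(x\in K\setminus S).$$
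This map preserves the weight $x-a(I)$. In weight $s$ its matrix is $\partial_s$ with the columns satisfying $s+a(I)\in S$ deleted. Those columns of $\partial_s$ are zero, because $S+K\subseteq K$. So the composite has rank $\sum_s\operatorname{rank}\partial_s$, and (2) follows. ∎

## 3. The rank of a random submatrix

Put $N=n+1$ and $e_0=-(e_1+\dots+e_n)\in k^n$. Every permutation of $e_0,\dots,e_n$ is induced by a linear automorphism of $k^n$.

Let $\mathcal E$ be the set of $p$-subsets of $\{0,\dots,n\}$, and let $\mathcal E'$ consist of those not containing $0$. For $U\subseteq\mathcal E$, let $r(U)$ be the dimension of the span of the vectors $e_J\in\bigwedge^pk^n$ with $J\in U$. Put $\tau=1-p/N$. Then
$$r(\mathcal E)=|\mathcal E'|=\tau|\mathcal E|,\qquad\binom n{p-1}=(1-\tau)|\mathcal E|,\qquad\binom{n-1}{p-1}=\frac Nn\,\tau(1-\tau)|\mathcal E|.\tag{3}$$

Set $a_0=0$ and $U_s=\{J\in\mathcal E:s+a(J)\in K\}$. We have $e_{\{0\}\cup I}=-\partial e_I$. Deleting the rows in $U_s\cap\mathcal E'$ amounts to taking the quotient by the corresponding basis vectors. Hence
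$$\operatorname{rank}\partial_s=r(U_s)-|U_s\cap\mathcal E'|.\tag{4}$$

We use the following published result.

**Sharp threshold theorem** (Russo's formula and Talagrand [Ta, Corollary 1.2]). *Choose each element of a finite set independently with probability $x\in(0,1)$. Let $\mu(x)$ be the probability of a nontrivial increasing event. Let $\iota_j(x)$ be the probability that $j$ is pivotal, meaning that changing the status of $j$ changes whether the event occurs. Then, for an absolute constant $c_0>0$,*
$$\mu'(x)=\sum_j\iota_j(x)\ \ge\ c_0\,\mu(x)(1-\mu(x))\log\frac1{\max_j\iota_j(x)}.$$

**Lemma 4.** *There is an absolute constant $C$ with the following property. Let $k$ be any field and let $N/2<p<N$. Let $U$ contain each $J\in\mathcal E$ independently, with probability $q_J$. Then*
$$\mathbb E\,r(U)\ \ge\ \sum_{J\in\mathcal E}\min(q_J,\tau)-\frac{C|\mathcal E|}{\log N}.$$

*Proof.* Let $V_x$ contain each element of $\mathcal E$ independently with probability $x$. Fix $J_0\in\mathcal E$. Let $\mu(x)$ be the probability that $e_{J_0}$ lies in the span of the $e_J$ with $J\in V_x\setminus\{J_0\}$. This is an increasing event, and by symmetry $\mu$ does not depend on $J_0$.

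The event is invariant under the permutations of $\{0,\dots,n\}$ that preserve $J_0$. Their orbits on $\mathcal E\setminus\{J_0\}$ have sizes $\binom pj\binom{N-p}j$, where $1\le j\le N-p<p$. Each size is at least $p>N/2$. Hence $\mu'\ge\frac N2\max_J\iota_J$.

If $\max_J\iota_J\ge N^{-1/2}$, this gives $\mu'\ge\sqrt N/2$. Otherwise the sharp threshold theorem gives $\mu'\ge\frac{c_0}2\mu(1-\mu)\log N$. In both cases $\mu'\ge c_1\mu(1-\mu)\log N$, with an absolute constant $c_1>0$. (This also holds if the event is trivial.) Integrating,
$$\int_0^1\mu(1-\mu)\,dx\le\frac1{c_1\log N}.\tag{5}$$

The nullity $\nu(V)=|V|-r(V)$ is nondecreasing in $V$. Adding an element to $V$ raises it by one if the new vector is already in the span, and leaves it unchanged otherwise. Thus $\frac{d}{dx}\mathbb E\,\nu(V_x)=|\mathcal E|\,\mu(x)$. By (3), $\int_0^1\mu=1-\tau$. Therefore
$$\frac{\mathbb E\,\nu(V_\tau)}{|\mathcal E|}=\int_0^\tau\mu\,dx=\int_\tau^1(1-\mu)\,dx.$$
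The function $\mu$ is nondecreasing. If $\mu(\tau)\le\frac12$, the first integrand is at most $2\mu(1-\mu)$ on $[0,\tau]$. Otherwise the second integrand is at most $2\mu(1-\mu)$ on $[\tau,1]$. By (5), $\mathbb E\,\nu(V_\tau)\le C|\mathcal E|/\log N$ with $C=2/c_1$.

Finally, couple $U$ and $V_\tau$ so that $U'=U\cap V_\tau$ contains $J$ with probability $\min(q_J,\tau)$. Then
$$r(U)\ge r(U')=|U'|-\nu(U')\ge|U'|-\nu(V_\tau).$$
Taking expectations proves the lemma. ∎

## 4. A decoupling lemma

The elements of a random realizable semigroup need not be independent. We show that they become nearly independent after we reveal a small amount of information.

Write $\mathbf H$ for Shannon entropy and $\mathbf I$ for mutual information. For a sequence $X=(X_x)_{x\in\mathbb Z}$ and a set $W\subseteq\mathbb Z$, write $X_W=(X_x)_{x\in W}$.

**Lemma 5.** *For $\varepsilon,\delta\in(0,1)$ and an integer $j\ge1$, there is a $\beta>0$ with the following property. Let $X$ be a random $\{0,1\}$-valued sequence that is deterministic outside a set $\Lambda$ of $L$ integers. Then there is a function $Z$ of $X$ such that $\mathbf H(Z)\le\varepsilon L$ and*
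$$\mathbb E_T\sum_{x\in\mathbb Z}\mathbf I(X_x;X_{x+T}\mid Z)\le\delta L$$
*for every random set $T\subseteq\mathbb Z$ satisfying $|T|\le j$ and $\max_t\Pr(t\in T)\le\beta$. Here the mutual information is computed for each fixed value of $T$.*

*Proof.* The sequence $X$ takes finitely many values. So we may choose a function $Z$ of $X$ minimizing
$$\mathbf H(Z)+\varepsilon\sum_x\mathbf H(X_x\mid Z).$$
Comparison with a constant function gives $\mathbf H(Z)\le\varepsilon L$. Comparison with $(Z,X_W)$ gives, for every $W\subseteq\mathbb Z$,
$$\sum_x\mathbf I(X_x;X_W\mid Z)\le|W\cap\Lambda|/\varepsilon.$$
Let $W$ contain each integer independently with probability $\eta=\varepsilon\delta/2$. Then
$$\mathbb E_W\sum_x\mathbf I(X_x;X_W\mid Z)\le\delta L/2.\tag{6}$$

Put $\beta=\delta^2\eta^j/(4j)$. Fix $x$, and define
$$Y(W)=\mathbb E_T\big[\eta^{-|T|}\,\mathbf 1(x+T\subseteq W)\big].$$
Then $\mathbb E_WY=1$. If $T'$ is an independent copy of $T$, then
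$$\mathbb E_WY^2=\mathbb E\,\eta^{-|T\cap T'|}\le1+\eta^{-j}\Pr(T\cap T'\ne\emptyset)\le1+\eta^{-j}j\beta=1+\delta^2/4.$$
So $\mathbb E_W|Y-1|\le\delta/2$.

Whenever $x+T\subseteq W$, we have $\mathbf I(X_x;X_{x+T}\mid Z)\le\mathbf I(X_x;X_W\mid Z)$. The latter quantity always lies in $[0,1]$. Consequently
$$\mathbb E_T\,\mathbf I(X_x;X_{x+T}\mid Z)\le\mathbb E_W\big[Y\cdot\mathbf I(X_x;X_W\mid Z)\big]\le\mathbb E_W\,\mathbf I(X_x;X_W\mid Z)+\delta/2.$$
Sum over $x\in\Lambda$ and use (6). The terms with $x\notin\Lambda$ vanish. ∎

Let $x_1,\dots,x_l$ be integers, possibly with repetitions. Consider the total variation distance between the conditional law of $(X_{x_1},\dots,X_{x_l})$ given $Z$ and the product of its marginals. Let $\Delta(x_1,\dots,x_l)$ be the expectation of this distance over $Z$. Pinsker's inequality, Jensen's inequality and the chain rule give
$$2\Delta(x_1,\dots,x_l)^2\le\sum_i\mathbf I\big(X_{x_i};(X_{x_{i'}})_{i'<i}\mid Z\big)\le\sum_i\mathbf I\big(X_{x_i};(X_{x_{i'}})_{i'\ne i}\mid Z\big).\tag{7}$$

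## 5. Proof of Theorem 1

### Setup

Fix $0<\varepsilon<1/2$, and choose the following in order:

- a multiple $N$ of $6$ such that $n=N-1\ge1/\varepsilon$ and $C/\log N\le\varepsilon$;
- $\delta=\varepsilon^62^{-N}$;
- $\beta$ as in Lemma 5, for $\varepsilon$, $\delta$ and $j=2^N$;
- an integer $M\ge2^N/\beta$.

Assume $g\ge2NM/\varepsilon$. All constants implied by $O(\cdot)$ in this section are absolute.

For each realizable semigroup of genus $g$, choose a field over which it is realizable. Divide these semigroups into classes according to the following data:

1. the Frobenius number $F$, which determines $d$;
2. the smallest $2NM$ elements of $K$;
3. the set $\mathcal B$ of the smallest $M$ positive elements of $S$;
4. the rank functions $r$ of Section 3 over the chosen field, for $N/2<p\le2N/3$.

Both $K\cap[0,2g)$ and $S\cap[1,2g]$ have at least $g$ elements. So the data in items 2 and 3 lie in these intervals. The number of possibilities in item 4 is bounded in terms of $N$. Thus, for fixed $\varepsilon$, the number of classes is bounded by a polynomial in $g$.

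Let $h(q)=-q\log q-(1-q)\log(1-q)$. It suffices to prove that every nonempty class $\mathcal C$ satisfies
$$\log|\mathcal C|\le g\log c+O\big((\varepsilon+h(\varepsilon))g\big).\tag{8}$$
The theorem then follows by letting first $g\to\infty$ and then $\varepsilon\to0$.

Choose $S$ uniformly from $\mathcal C$, and put $X_x=\mathbf 1(x\in K)$. Since $K$ and $F$ determine $S$, we have $\mathbf H(X)=\log|\mathcal C|$. Apply Lemma 5 with $\Lambda=\{0,\dots,2g-1\}$ to obtain $Z$. Put
$$q_x=\Pr(X_x=1\mid Z),\qquad\mathcal R=\{x:\varepsilon\le q_x\le1-\varepsilon\}.$$
These depend on $Z$. We always have $q_x=0$ for $x<0$ and $q_x=1$ for $x>F$. Define the numbers
$$u=\mathbb E\sum_{x\in\mathcal R}q_x,\qquad v=\mathbb E\sum_{x\in\mathcal R}(1-q_x).$$

### Step 1. Counting gaps

Let $\kappa$ be the largest of the elements in item 2, and let $\lambda=\max\mathcal B$. Within the class, $X_x$ is deterministic for $x\le\kappa$ and for $x\ge F-\lambda$. So every $x\in\mathcal R$ satisfies $\kappa<x<F-\lambda$.

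Exactly $(g-d)-(\kappa+1-2NM)$ integers greater than $\kappa$ lie outside $K$. This number bounds $v$, so
$$d+\kappa\le g-v+\varepsilon g.\tag{9}$$
The elements of $K$ less than $F-\lambda$ correspond to the gaps greater than $\lambda$. There are $g-(\lambda-M)$ of these, so
$$u\le g-\lambda+\varepsilon g.\tag{10}$$

### Step 2. Closure under addition

Let $b\in\mathcal B$. Since $K+b\subseteq K$, we have $X_x\le X_{x+b}$, and so $q_x\le q_{x+b}$. In each residue class modulo $b$, the elements of $\mathcal R$ are therefore consecutive. Hence
$$|\mathcal R|\le b+\#\{x:x\in\mathcal R,\ x+b\in\mathcal R\}\le\lambda+\varepsilon^{-2}\sum_{x\in\Lambda}q_x(1-q_{x+b}).$$

Given $Z$, the event $\{X_x=1,\ X_{x+b}=0\}$ has probability zero. Under the product of the marginals it has probability $q_x(1-q_{x+b})$. Thus $\mathbb E[q_x(1-q_{x+b})]\le\Delta(x,x+b)$.

Now choose $b$ uniformly from $\mathcal B$. Lemma 5 applies to $T=\{b\}$, because $1/M\le\beta$. By (7) and Cauchy–Schwarz,
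$$\mathbb E_b\sum_{x\in\Lambda}\Delta(x,x+b)\le2g\sqrt\delta\le2\varepsilon^3g.$$
It follows that $u+v=\mathbb E|\mathcal R|\le\lambda+2\varepsilon g$. Adding (10) gives
$$2u\le g-v+3\varepsilon g.\tag{11}$$

### Step 3. The obstruction

For $0<\tau<1$, define
$$\psi_\tau(q)=\min\Big(\frac q\tau,\frac{1-q}{1-\tau}\Big)=\frac{\min(q,\tau)-\tau q}{\tau(1-\tau)}.$$
We claim that
$$\mathbb E\sum_x\psi_\tau(q_x)\le g-v+O(\varepsilon g)\qquad\text{for all }\tau\in[\tfrac13,\tfrac12].\tag{12}$$

On this interval $\psi_\tau(q)$ is $9$-Lipschitz in $\tau$, and at most $2g$ terms of the sum are nonzero. Since $1/N\le\varepsilon$, it suffices to treat $\tau=1-p/N$ with $N/2<p\le2N/3$. Fix such a $p$, and use the notation of Section 3.

*Choice of the $a_i$.* Divide $[0,2g)$ into $2N$ intervals of length $g/N$. One of them contains at least $M$ of the elements in item 2. Let $\mathcal A$ be a set of $M$ such elements. Choose $a_1,\dots,a_n$ uniformly from $\mathcal A$, independently of each other and of $S$. These numbers lie in $K$ for every member of the class, and they are at most $\kappa$.

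Let $\Sigma$ be the set of integers in $[-p\max\mathcal A,\ F-(p-1)\min\mathcal A]$. Then
$$|\Sigma|=F+1+\max\mathcal A+(p-1)(\max\mathcal A-\min\mathcal A)\le5g.$$
If $s\notin\Sigma$, the numbers $s+a(J)$ for $J\in\mathcal E$ are either all negative or all greater than $F$.

*Approximate independence.* For $J\in\mathcal E$, put
$$T_J=\{a(J')-a(J):J'\in\mathcal E,\ J'\ne J\}.$$
Two distinct $p$-subsets differ in some index $i\ge1$. So each difference $a(J')-a(J)$ takes any given value with probability at most $1/M$. Hence $|T_J|\le2^N$ and $\Pr(t\in T_J)\le2^N/M\le\beta$ for all $t$. Lemma 5 therefore applies to each $T_J$.

Write $\Delta_s=\Delta\big((s+a(J))_{J\in\mathcal E}\big)$. By (7),
$$\mathbb E_a\sum_s\Delta_s^2\le\frac12\sum_{J\in\mathcal E}\mathbb E_a\sum_x\mathbf I(X_x;X_{x+T_J}\mid Z)\le|\mathcal E|\,\delta g\le\varepsilon^2g.$$
By Cauchy–Schwarz,
$$\mathbb E_a\sum_{s\in\Sigma}\Delta_s\le3\varepsilon g.\tag{13}$$

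*The expected rank.* Put
$$\Theta_s=\sum_{J\in\mathcal E}\min(q_{s+a(J)},\tau)-\sum_{J\in\mathcal E'}q_{s+a(J)}.$$
This vanishes for $s\notin\Sigma$, since $|\mathcal E'|=\tau|\mathcal E|$.

By (4) and item 4, $\operatorname{rank}\partial_s$ is the same function of $U_s$ for every member of the class. This function takes values in $[0,|\mathcal E|]$. Fix $a$, and compare the conditional law of $U_s$ given $Z$ with the product of its marginals. Lemma 4 applies to the product law, and we get
$$\mathbb E_S\operatorname{rank}\partial_s\ge\mathbb E_S\,\Theta_s-|\mathcal E|(\varepsilon+\Delta_s).$$
Sum over $s\in\Sigma$ and average over $a$. Theorem 2 and (13) give
$$\mathbb E\sum_{s\in\mathbb Z}\Theta_s\le\binom{n-1}{p-1}d+8\varepsilon g|\mathcal E|.\tag{14}$$

*Evaluating the sum.* Put $\gamma_J=\tau-\mathbf 1(J\in\mathcal E')$. Then $\sum_J\gamma_J=0$, so
$$\Theta_s=\tau(1-\tau)\sum_{J\in\mathcal E}\psi_\tau(q_{s+a(J)})+\sum_{J\in\mathcal E}\gamma_J\,(q_{s+a(J)}-q_s).$$
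By telescoping, $\sum_s(q_{s+a(J)}-q_s)=a(J)$. Each index $i\ge1$ lies in $\binom n{p-1}$ members of $\mathcal E$ and in $\binom{n-1}{p-1}$ members of $\mathcal E'$. So (3) gives
$$\sum_J\gamma_J\,a(J)=\Big(\tau\binom n{p-1}-\binom{n-1}{p-1}\Big)\sum_{i=1}^na_i=-\tau(1-\tau)|\mathcal E|\cdot\frac1n\sum_{i=1}^na_i.$$
Since $a_i\le\kappa$, we obtain
$$\sum_s\Theta_s\ge\tau(1-\tau)|\mathcal E|\Big(\sum_x\psi_\tau(q_x)-\kappa\Big).$$

Insert this in (14) and divide by $\tau(1-\tau)|\mathcal E|$. Using (3), $\tau(1-\tau)\ge2/9$ and $d\le g$, we find
$$\mathbb E\sum_x\psi_\tau(q_x)\le\frac Nn\,d+\kappa+36\varepsilon g\le d+\kappa+37\varepsilon g.$$
Together with (9), this proves (12).

### Step 4. The entropy bound

By subadditivity of entropy,
$$\log|\mathcal C|\le\mathbf H(Z)+\sum_x\mathbf H(X_x\mid Z)\le2\varepsilon g+2h(\varepsilon)g+\mathbb E\sum_{x\in\mathcal R}h(q_x).\tag{15}$$
The binary entropy function is the average of the functions $\psi_\tau$:
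$$\int_0^1\psi_\tau(q)\,d\tau=\int_0^q\frac{1-q}{1-\tau}\,d\tau+\int_q^1\frac q\tau\,d\tau=h(q).$$
So the last term of (15) equals $\int_0^1\Psi(\tau)\,d\tau$, where $\Psi(\tau)=\mathbb E\sum_{x\in\mathcal R}\psi_\tau(q_x)$.

Put $\theta=1-1/c=0.375\ldots$, which lies in $[\frac13,\frac12]$. We bound $\Psi$ on three intervals.

- On $(0,\theta]$, the definition of $\psi_\tau$ gives $\Psi(\tau)\le v/(1-\tau)$.
- On $[\theta,\frac12]$, inequality (12) gives $\Psi(\tau)\le g-v+O(\varepsilon g)$.
- On $[\frac12,1)$, the definition of $\psi_\tau$ gives $\Psi(\tau)\le u/\tau$.

Integrating and applying (11), we get
$$\begin{aligned}\int_0^1\Psi\,d\tau&\le v\log c+(g-v)\Big(\frac1c-\frac12\Big)+u\log2+O(\varepsilon g)\\&\le v\log c+(g-v)\Big(\frac1c-\frac{1-\log2}2\Big)+O(\varepsilon g).\end{aligned}$$
By (1), the right side is $g\log c+O(\varepsilon g)$. With (15), this proves (8) and hence Theorem 1. ∎

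## 6. Limits of the method

Theorem 1 answers Hurwitz's question in the sense of density, with semigroups ordered by genus. It does not classify Weierstrass semigroups. In particular, (2) gives no information about symmetric semigroups, for which $K=S$, although some of these are not Weierstrass [To].

If semigroups are ordered by Frobenius number, the typical gap density in $(m,2m)$ is $1/2$ (see [BKS]). This is exactly the boundary case of our argument, and we make no claim about that ordering.

I do not expect the constant $c$ to be optimal. It would be interesting to know whether the number of Weierstrass semigroups of genus $g$ grows exponentially at all.
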